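# The Lifespan of Radial 3D Half-Wave Maps into the Hyperbolic Plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** The half-wave maps equation is energy supercritical in three dimensions, and the global results in the literature require small data. We settle the large data problem for radial maps into the hyperbolic plane. The lifespan of every smooth radial solution is given by an exact formula. It is the first time at which multiplication by the initial datum, written in the Poincaré disc, fails to be a strict contraction for a weighted norm built from the free half-wave flow. Singularities form only at the origin, where the map escapes to infinity. We deduce a global existence theorem in a critical norm with the optimal constant, blow-up for all data of large mean oscillation on a centred ball, and blow-up for an open dense set of radial data below the critical regularity. We also give explicit finite energy solutions which blow up stably within the radial class.

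## 1. Introduction

We study the Cauchy problem

$$\partial_t\phi=\eta\,(\phi\times|D|\phi),\qquad \phi(0)=\phi_0 \tag{1.1}$$

for half-wave maps from $\mathbb R\times\mathbb R^3$ into the hyperbolic plane $\mathbb H^2=\{\phi_3^2-\phi_1^2-\phi_2^2=1,\ \phi_3>0\}$. Here $|D|=(-\Delta)^{1/2}$ and $\eta=\operatorname{diag}(1,1,-1)$. Omitting $\eta$ gives the equation for maps into the sphere. The symmetry $\phi(t,x)\mapsto\phi(\lambda t,\lambda x)$ makes $\dot H^{3/2}$ and $\dot B^{3/2}_{2,1}$ critical spaces. Solutions tending to $p=(0,0,1)$ at infinity conserve the mass and the energy

$$M=\int(\phi_3-1)\,dx,\qquad E=\iint\frac{\cosh d(\phi(x),\phi(y))-1}{|x-y|^4}\,dx\,dy, \tag{1.2}$$

where $d$ is the hyperbolic distance. Both are positive, and both are supercritical.

For the sphere, Krieger and Sire [10] proved global regularity for data small in $\dot B^{n/2}_{2,1}$ in dimensions $n\ge5$, and Kiesenhofer and Krieger [9] reached $n=4$. Marsden [13] treated $n=3$ under additional assumptions of angular regularity and decay. For the hyperbolic plane, Liu [12] obtained the small data theorem in high dimensions, and Reyes Farina [15] studied uniqueness for $n\ge3$. These works leave open what happens to large solutions. Negative curvature is usually regarded as the defocusing sign, and we know of no earlier example of blow-up for (1.1).

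We answer this question for radial data. Let $\mathcal X$ be the set of radial maps $\phi_0:\mathbb R^3\to\mathbb H^2$ with $\phi_0-p\in H^\infty=\bigcap_kH^k$. Each generates a smooth solution on a maximal interval $(-T_-,T_+)$, by Theorem 1.4 below. We use the Poincaré disc coordinate

$$\zeta=\frac{z}{1+\phi_3},\qquad z=\phi_1+i\phi_2,\qquad|\zeta|<1.$$

To the initial datum we associate the function

$$N(t)=\sup_g\frac{\big\|\,|x|\,e^{-it|D|}(\zeta_0g)\big\|_{L^2(\mathbb R^3)}}{\big\|\,|x|\,e^{-it|D|}g\big\|_{L^2(\mathbb R^3)}}, \tag{1.3}$$

where $g$ ranges over nonzero radial functions with $\langle x\rangle g\in L^2$. It involves only $\zeta_0$ and the free flow, and $N(0)=\|\zeta_0\|_\infty<1$.

**Theorem 1.1.** *For every $\phi_0\in\mathcal X$,*

$$T_\pm=\inf\{t>0:\ N(\pm t)\ge1\},$$

*with $\inf\emptyset=\infty$. Suppose $T_+<\infty$. Then for every $\delta>0$ the solution and each of its spatial derivatives are bounded on $[0,T_+)\times\{|x|\ge\delta\}$, whereas for some $c>0$*

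$$\sup_x\phi_3(t,x)\ge\frac{c}{T_+-t}.$$

Since $N(t)$ is a seminorm in $\zeta_0$, the data whose solution exists on a given compact time interval form a convex set in the disc coordinate. To state further consequences, let $\|\zeta_0\|_{\mathbb A}=(2\pi)^{-3}\|\hat\zeta_0\|_{L^1}$ be the Wiener norm. It is scale invariant, and $\dot B^{3/2}_{2,1}\hookrightarrow\mathbb A$.

**Theorem 1.2.** *Let $\phi_0\in\mathcal X$.*

1. *If $\|\zeta_0\|_{\mathbb A}<1$, the solution is global. This fails if $1$ is replaced by any larger constant.*
2. *Suppose that on some ball $B_R$ centred at the origin*
$$\frac1{|B_R|^2}\iint_{B_R\times B_R}\cosh d(\phi_0(x),\phi_0(y))\,dx\,dy\ge71. \tag{1.4}$$
*Then $\min(T_+,T_-)\le R$. If moreover $\zeta_0$ is real on $B_R$, then $\max(T_+,T_-)\le R$.*
3. *For every $\delta>0$ and $0\le s<3/2$, the data with $T_+<\delta$ contain a subset of $\mathcal X$ which is open and dense in the $H^s$ topology.*

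In (2) nothing is assumed about $\phi_0$ outside $B_R$. Blow-up can also be seen in closed form.

**Theorem 1.3.** *For $a,\kappa>0$, the formula*

$$\zeta(t,x)=\frac{2a\kappa}{|x|^2+(a-it)^2+\kappa^2} \tag{1.5}$$

*defines a smooth finite energy solution of (1.1) on the set of times $t^2>\kappa^2-a^2$. If $\kappa\ge a$, it blows up as $t$ increases to $-\tau$, where $\tau=\sqrt{\kappa^2-a^2}$, and*

$$\phi_3(t,0)=1+\frac{8a^2\kappa^2}{(t^2-\tau^2)^2}.$$

*If $\kappa>a$, this blow-up is stable: for each $s<-\tau$, the function $T_+$ on $\mathcal X$ is continuous at the datum $\zeta(s)$ with respect to the norm $\mathbb A$.*

As $|\zeta(s)|\le\kappa/|s|$, there are data arbitrarily close to a constant in $L^\infty$ which blow up. All our results use radial symmetry, and we make no claim about non-radial perturbations.

We now describe the proof. We encode $\phi$ as a matrix $U$ with $U^2=1$, regarded as an even function on the line. With $\mathcal H$ the Hilbert transform, we show that multiplication by $xU(t)$ is similar to the explicit operator

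$$L_t=xU_0+t\mathcal H. \tag{1.6}$$

The similarity is the propagator of a linear equation which carries a positive density. The variance of this density is an explicit quadratic polynomial in time. As in Glassey's argument [8], the solution must cease to exist before this polynomial becomes negative. This gives the upper bound for the lifespan.

The lower bound is harder. We recover $U(t)$ from the resolvent of $L_t$ and prove a limiting absorption principle, in the manner of Agmon [1], which is uniform up to the blow-up time. The operator $L_t$ is symmetric only for an indefinite form, so complex eigenvalues, real resonances and embedded eigenvalues must each be excluded. The conservation laws (1.2) do the last of these away from the origin. The only obstruction left is a null vector of $L_t$, and this forces $N(t)\ge1$.

Section 2 constructs the similarity. Section 3 reduces Theorem 1.1 to a regularity statement, which is proved in Sections 4–6. Theorems 1.2 and 1.3 are proved in Sections 7 and 8. The following standard result is postponed to Section 9.

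**Theorem 1.4.** *If $\phi_0:\mathbb R^3\to\mathbb H^2$ and $\phi_0-p\in H^\infty$, then (1.1) has a unique maximal solution with $\phi-p\in C^\infty((-T_-,T_+);H^\infty)$. It conserves $M$ and $E$, and it is radial if $\phi_0$ is. If $T_+<\infty$, then $\|\phi(t)\|_{C^2}$ is unbounded on $[0,T_+)$.*

We close with the one-dimensional theory, from which several of our ideas come. There the equation is a continuum limit of classical spin chains [18, 11]. Gérard and Lenzmann [5] found a Lax pair for both targets, and our operator $B$ below is a radial modification of theirs. Resolvent formulas for solutions, introduced by Gérard [4] for the Benjamin–Ono equation, led to global wellposedness for the sphere in [6, 7, 16]. Our Lemma 3.2 is in the spirit of the exclusion of real eigenvalues in [6]. The rational solutions of [2] suggested looking for (1.5). For supercritical blow-up in a different defocusing equation, see [14].

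### 1.1. Notation

Radial functions on $\mathbb R^3$ are identified with even functions on $\mathbb R$. In Sections 2–6, all function spaces and operators are on $\mathbb R$ unless stated otherwise. We write $\|\cdot\|$ for the $L^2$ norm, and

$$D=-i\partial_x,\qquad\mathcal H=\operatorname{sgn}D,\qquad\Pi_\pm=\tfrac12(1\pm\mathcal H),\qquad f_\pm=\Pi_\pm f.$$

The even and odd parts of $f$ are $f^e$ and $f^o$. We set $\mathcal D=\{f\in L^2:xf\in L^2\}\subset L^1$, and $\mathbb C_+$ is the open upper half-plane. For $\mathbb C^2$-valued functions we use the indefinite form

$$\langle f,g\rangle=\int f^*Jg\,dx,\qquad J=\operatorname{diag}(1,-1).$$

## 2. Preliminaries

### 2.1. Reduction to the line

Up to a constant, $f\mapsto xf$ is a unitary map from radial $L^2(\mathbb R^3)$ onto odd $L^2(\mathbb R)$ which intertwines the Laplacians. The three-dimensional half-Laplacian therefore becomes $\Lambda f=x^{-1}|D|(xf)$, with $\Lambda1=0$. Set

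$$U=\begin{pmatrix}\phi_3&-\bar z\\ z&-\phi_3\end{pmatrix},\qquad V=xU,\qquad Z=V-xJ.$$

Then $U-J$, $Z$ and $\Lambda U$ lie in $H^\infty(\mathbb R)$, and (1.1) reads

$$U^2=1,\qquad\partial_tU=-\tfrac i2[U,\Lambda U]. \tag{2.1}$$

The matrix $JU$ is Hermitian, with $(2\phi_3)^{-1}\le JU\le2\phi_3$. We put

$$|v|_t^2=v^*JU(t,x)v,\qquad\|f\|_t^2=\int|f|_t^2\,dx.$$

The matrix $U(t)$ is an isometry for $|\cdot|_t$. Its eigenvectors for $+1$ and $-1$ are $(1,\zeta)$ and $(\bar\zeta,1)$, on which $v^*Jv$ is positive and negative respectively. We write $P_\pm=\frac12(1\pm U_0)$.

The Fourier transform gives

$$[x,|D|]=i\mathcal H,\qquad[x,\mathcal H]f=\frac i\pi\int f,\qquad e^{it|D|}xe^{-it|D|}=x+t\mathcal H. \tag{2.2}$$

In particular, $x$ and $\mathcal H$ commute on odd functions.

The operator $L_t=V_0+t\mathcal H$, with domain $\mathcal D$, reverses parity and is symmetric for $\langle\cdot,\cdot\rangle$. Any $f\in L^2$ with $L_tf\in L^2$ lies in $\mathcal D$. By (2.2), $N(t)$ is the supremum of $\|(x+t\mathcal H)(\zeta_0g)\|/\|(x+t\mathcal H)g\|$ over odd $g\in\mathcal D$. For $\Psi=(g,\zeta_0g)$ we have $L_t\Psi=(x+t\mathcal H)\Psi$, and hence

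$$Q_t(\Psi):=\langle L_t\Psi,L_t\Psi\rangle=\|(x+t\mathcal H)g\|^2-\|(x+t\mathcal H)(\zeta_0g)\|^2. \tag{2.3}$$

Thus $N(t)>1$ exactly when $Q_t(\Psi)<0$ for some odd $\Psi\in\mathcal D$ with $U_0\Psi=\Psi$.

### 2.2. A transport equation

Given a smooth radial solution, define

$$B=-\tfrac i2\big(U|D|+|D|U-\Lambda U\big),$$

where the last term is a multiplication operator. It preserves parity and is skew for $\langle\cdot,\cdot\rangle$. On odd functions put $\mathcal A=\mathcal Hx=x\mathcal H$.

**Lemma 2.1.** *On functions $\Psi$ with $\Psi,x\Psi\in H^\infty$,*

$$[B,U]=\partial_tU,\qquad[x,B]=\tfrac12(U\mathcal H+\mathcal HU).$$

*If $\Psi$ is odd, then also $[\mathcal A,B]\Psi=U\Psi$.*

*Proof.* Since $U^2=1$, the operator $U|D|+|D|U$ commutes with $U$. The first identity now follows from (2.1), and the second from (2.2).

For the third, let $b_f=f|D|+|D|f-\Lambda f$ for a scalar even function $f$. It suffices to show that $[\mathcal A,b_f]\Psi=2if\Psi$. For constant $f$ this follows from (2.2), so we may assume that $f$ and $h=xf$ lie in $H^\infty$. Let

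$$\beta_h=h|D|+|D|h-(|D|h).$$

Its Fourier kernel is a multiple of $\hat h(\xi-\xi')(|\xi|+|\xi'|-|\xi-\xi'|)$, which vanishes when $\xi\xi'<0$. Hence $\beta_h$ commutes with $\mathcal H$. By (2.2),

$$\mathcal Ab_f\Psi=\mathcal H\big(\beta_h\Psi+i\mathcal H(f\Psi)\big)=\mathcal H\beta_h\Psi+if\Psi,\qquad b_f(x\mathcal H\Psi)=\beta_h\mathcal H\Psi-if\Psi.$$

Subtracting gives the claim. ∎

**Proposition 2.2.** *For $t\in(-T_-,T_+)$ there are invertible operators $S(t)$ on $L^2(\mathbb R;\mathbb C^2)$, locally uniformly bounded together with their inverses. They preserve parity and $\langle\cdot,\cdot\rangle$, commute with $\mathcal H$, map $\mathcal D$ onto $\mathcal D$, and satisfy:*

(a) *$V(t)S(t)=S(t)L_t$ on $\mathcal D$;*

(b) *$U(t)S(t)f=S(t)U_0f$ and $\|S(t)f\|_t=\|f\|_0$ for odd $f$;*

(c) *$\int S(t)f=\int f$ for $f\in\mathcal D$.*

*Proof.* The operator $B+iU|D|$ is bounded on every $H^k$. The positive matrix $JU$ symmetrizes $U$, since $(JU)U=J$. Thus $\partial_t\Psi=B\Psi$ is a linear symmetrizable hyperbolic system, wellposed in every $H^k$ in both time directions. As $[x,B]$ is bounded on $H^k$, the flow also preserves $\mathcal D$ and the condition $x\Psi\in H^\infty$.

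On odd functions let $S(t)$ be its propagator, and on even functions set $S(t)=\mathcal HS(t)\mathcal H$. Then $S(t)$ commutes with $\mathcal H$ and preserves the form. The identity $[B,U]=\partial_tU$ gives (b).

Let $\Psi$ be odd with $\Psi,x\Psi\in H^\infty$. Lemma 2.1 gives

$$(\partial_t-B)\mathcal AS(t)\Psi=U(t)S(t)\Psi=S(t)U_0\Psi.$$

Therefore $\mathcal AS(t)\Psi=S(t)(\mathcal A+tU_0)\Psi$. Replacing $\Psi$ by $U_0\Psi$ and applying $\mathcal H$ yields (a) for such $\Psi$, and by density for all odd $\Psi\in\mathcal D$.

For even $\chi\in L^2$ and odd $\Psi\in\mathcal D$ we now have $\langle V(t)S\Psi,S\chi\rangle=\langle L_t\Psi,\chi\rangle$. By duality, $S\chi\in\mathcal D$ if and only if $\chi\in\mathcal D$, and (a) holds for $\chi$.

Part (c) is trivial for odd functions. Let $\chi\in\mathcal D$ be even, and put $f=\frac{x}{1+x^2}v$ with $v\in\mathbb C^2$. By (2.2), $\mathcal H\chi-f\in\mathcal D$ exactly when $v=\frac i\pi\int\chi$. Fix this $v$. The functions

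$$x|D|f,\qquad x|D|((U-J)f)=|D|(Zf)+i\mathcal H((U-J)f),\qquad x(\Lambda U)f=(|D|Z)f$$

lie in $L^2$, so $Bf\in\mathcal D$. Duhamel's formula gives $Sf-f\in\mathcal D$. Hence

$$\mathcal HS\chi-f=S(\mathcal H\chi-f)+(Sf-f)\in\mathcal D,$$

which proves (c). ∎

## 3. Reduction to the main proposition

The symmetry $\zeta(t)\mapsto\bar\zeta(-t)$ exchanges $N(t)$ and $N(-t)$, so it suffices to prove Theorem 1.1 for positive times. We will deduce it from the following statement.

**Proposition 3.1 (Main proposition).** *Suppose $T=T_+<\infty$. For all $k$ and all $\delta>0$,*

$$\sup_{0\le t<T}\|U(t)\|_{C^k(\{|x|\ge\delta\})}<\infty.$$

*If $L_T$ is injective, the same holds with $\delta=0$.*

We need three lemmas.

**Lemma 3.2.** *If $\ker(L_t-\lambda)\ne\{0\}$, then this kernel contains a function with nonzero integral.*

*Proof.* Suppose all its elements have integral zero. If $\psi$ lies in the kernel, then so does $x\psi$, by (2.2). The eigenvalue equation gives $\|x\psi\|\le C\|\psi\|$ on the kernel, so $\|x^k\psi\|\le C^k\|\psi\|$ for all $k$. Thus $\psi$ has compact support and all its moments vanish. Hence $\psi=0$. ∎

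**Lemma 3.3.** *On every compact subinterval of $(-T_-,T_+)$ we have $\sup N<1$.*

*Proof.* Let $\Psi=(g,\zeta_0g)$ with $g\in\mathcal D$ odd. By Proposition 2.2, $U(t)S\Psi=S\Psi$ and

$$Q_t(\Psi)=\langle V(t)S\Psi,V(t)S\Psi\rangle=\|xS\Psi\|_t^2\ge c\|L_t\Psi\|^2\ge c\|(x+t\mathcal H)g\|^2,$$

with $c>0$ locally uniform in $t$. By (2.3), $N(t)^2\le1-c$. ∎

**Lemma 3.4.** *If $L_t$ is not injective, then $N(t)\ge1$.*

*Proof.* Taking the even part of the function in Lemma 3.2, we find an even $\chi=(\chi_1,\chi_2)\neq0$ with $L_t\chi=0$. Pairing with $(g,\zeta_0g)$, for odd $g\in\mathcal D$, gives

$$\big((x+t\mathcal H)g,\chi_1\big)_{L^2}=\big((x+t\mathcal H)(\zeta_0g),\chi_2\big)_{L^2}.$$

By (2.2), the functions $(x+t\mathcal H)g$ are dense in even $L^2$. Hence $\|\chi_1\|\le N(t)\|\chi_2\|$.

Next, $L_t$ acts on $(\bar\zeta_0g,g)$ as $-(x-t\mathcal H)$, and $(x-t\mathcal H)\bar f=\overline{(x+t\mathcal H)f}$. The same argument therefore gives $\|\chi_2\|\le N(t)\|\chi_1\|$. So $N(t)\ge1$. ∎

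*Proof of Theorem 1.1.* By Lemma 3.3, $N<1$ on $[0,T_+)$. Suppose $T=T_+<\infty$. Proposition 3.1 gives the bounds away from the origin. If $L_T$ were injective, it would also bound $\phi(t)$ in $C^2(\mathbb R^3)$, contradicting Theorem 1.4. So $N(T)\ge1$ by Lemma 3.4, and the formula for $T_+$ follows.

For the rate, choose an even $\chi\in\ker L_T$ with $\int\chi\ne0$. Put $\chi_t=S(t)\chi$ and $m(t)=\sup_x\phi_3(t,x)$. Then

$$\mathcal H\chi_t=S(t)\mathcal H\chi,\qquad V(t)\chi_t=S(t)L_t\chi=(t-T)S(t)\mathcal H\chi.$$

As $\mathcal H\chi$ is odd, Proposition 2.2(b) gives $\|\chi_t\|\lesssim m(t)^{1/2}$ and $\|x\chi_t\|\lesssim m(t)^{1/2}(T-t)$. By part (c),

$$\Big|\int\chi\Big|^2=\Big|\int\chi_t\Big|^2\lesssim\|\chi_t\|\,\|x\chi_t\|\lesssim m(t)(T-t).\qquad∎$$

## 4. The resolvent equation

In Sections 4–6 we assume $T=T_+<\infty$. By Proposition 2.2, $L_t-\lambda$ is invertible for $0\le t<T$ and $\lambda\in\mathbb C_+$. We seek bounds which are uniform as $t\to T$ and $\operatorname{Im}\lambda\to0$.

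Fix an integer $m\ge3$. Let $X=\mathbb C^2\oplus H^m$ be the space of functions $F=c+F_0$, with $c$ constant and $F_0\in H^m$. For $\mu\in\mathbb C_+$ put

$$G_\mu=(V_0-\mu)^{-1}=\frac{P_+}{x-\mu}-\frac{P_-}{x+\mu}. \tag{4.1}$$

For $f\in H^m$, the Cauchy integrals

$$\int\frac{f}{x-\mu}=2\pi i\,f_+(\mu),\qquad\int\frac f{x+\mu}=-2\pi i\,f_-(-\mu)$$

have $m-1$ bounded derivatives on $\mathbb C_+$ and tend to zero as $|\mu|\to\infty$. Apply this to products of $P_\pm F$ with test functions. It follows that $G_\mu:X\to H^{-m}$ has $m-1$ bounded derivatives in $\mu$, in operator norm. The same is true of $F\mapsto\int G_\mu F$, where we take principal values at infinity; the constant part of $F$ contributes an extra term $i\pi c$, independent of $\mu$. In particular, both maps extend continuously to real $\mu$.

Next let

$$\Gamma\psi=[V_0,\Pi_+]\psi=\frac i{2\pi}J\int\psi+[Z_0,\Pi_+]\psi. \tag{4.2}$$

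The Fourier kernel of $[Z_0,\Pi_+]$ is supported in $\xi\xi'<0$, where $|\xi-\xi'|=|\xi|+|\xi'|$. Since $Z_0\in H^\infty$, this operator is Hilbert–Schmidt from $H^{-m}$ to every $H^k$. The same holds for $K=[\mathcal H,U_0]$.

Suppose $(L_t-\lambda)\psi=h$, with $\psi\in\mathcal D$ and $h\in H^m$, and put $F=\Gamma\psi$. Applying $\Pi_\pm$ to the equation gives

$$\psi_+=G_{\lambda-t}(h_++F),\qquad\psi_-=G_{\lambda+t}(h_--F). \tag{4.3}$$

Define $\mathcal T(t,\lambda):X\to X\times H^{-m}\times H^{-m}$ by

$$\mathcal TF=\big(F-\Gamma(G_{\lambda-t}-G_{\lambda+t})F,\ \ \Pi_-G_{\lambda-t}F,\ \ \Pi_+G_{\lambda+t}F\big).$$

Then (4.3) implies

$$\mathcal TF=\big(\Gamma(G_{\lambda-t}h_++G_{\lambda+t}h_-),\ \ -\Pi_-G_{\lambda-t}h_+,\ \ \Pi_+G_{\lambda+t}h_-\big). \tag{4.4}$$

The operator $\mathcal T$ is norm continuous on $[0,T]\times\overline{\mathbb C_+}$, and its first component is the identity minus a compact operator.

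**Lemma 4.1.** *Let $0\le\delta\le1$, and suppose $\mathcal T(T,\lambda)$ is injective for all $\lambda\in\overline{\mathbb C_+}$ with $|\lambda|\ge\delta$. Then there are $t_0<T$ and $C$ such that $F=\Gamma(L_t-\lambda)^{-1}h$ satisfies*

$$\|\partial_\lambda^jF\|_X\le C\|h\|_{H^m}$$

*for $t_0<t<T$, $\lambda\in\mathbb C_+$, $|\lambda|\ge\delta$ and $0\le j\le m-1$.*

*Proof.* We first show that $\|F\|_X\lesssim\|\mathcal TF\|$ in this range, for every $F=c+F_0\in X$.

As $|\mu|\to\infty$, the functions $G_\mu F$ with $\|F\|_X\le1$ stay bounded in $H^{-m}$. Their pairing with any $C_c^\infty$ function tends to zero uniformly in $F$. By compactness, $\|[Z_0,\Pi_+]G_\mu\|_{X\to H^m}\to0$. Moreover $\int(G_{\lambda-t}-G_{\lambda+t})c\to0$ as $|\lambda|\to\infty$, because the terms $i\pi c$ cancel. The first component of $\mathcal T$ therefore gives

$$\|F_0\|_{H^m}\le\|\mathcal TF\|+o(1)\|F\|_X,\qquad|c|\le\|\mathcal TF\|+C\|F_0\|_{H^m}+o(1)|c|.$$

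This proves the bound for large $|\lambda|$, uniformly in $t\in[0,T]$.

For each remaining $\lambda$, injectivity and the compactness in the first component imply that $\mathcal T(T,\lambda)$ is bounded below. By continuity this persists in a neighbourhood of $(T,\lambda)$, and finitely many such neighbourhoods suffice.

Finally, differentiate (4.4) in $\lambda$. The derivatives of $\mathcal T$ and of the right side are bounded up to order $m-1$, so the lemma follows by induction on $j$. ∎

## 5. Excluding outgoing solutions

We now verify the hypothesis of Lemma 4.1.

**Lemma 5.1.** *The operator $L_T$ has no nonzero eigenvalue.*

*Proof.* Let $L_T\psi=\lambda\psi$, with $\lambda\ne0$ and $0\ne\psi\in\mathcal D$. Put $\Theta=\psi^o$. Then $L_T\Theta=\lambda\psi^e$, so $\Theta\neq0$ and $L_T^2\Theta=\lambda^2\Theta$. Since $\mathcal H\Theta\in\mathcal D$, we have $L_t\Theta\in\mathcal D$ for all $t$, and $L_t^2\Theta$ is a polynomial in $t$ with coefficients in $L^2$.

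Set $\Theta_t=S(t)\Theta$. As $V(t)^2=x^2$, Proposition 2.2 gives

$$\|\Theta_t\|_t=\|\Theta\|_0,\qquad\|(x^2-\lambda^2)\Theta_t\|_t=\|(L_t^2-L_T^2)\Theta\|_0\lesssim T-t. \tag{5.1}$$

Letting $t\to T$ shows that $\lambda^2\in[0,\infty)$. So $\lambda$ is real.

We claim that mass cannot concentrate on the sphere of radius $r=|\lambda|$: for some $\alpha>0$ and all small $\rho$,

$$\int_{|x-r|<\rho}\phi_3(t,x)\,dx\lesssim\rho^\alpha\qquad\text{uniformly in }t<T. \tag{5.2}$$

The angular average of $|x-y|^{-4}$ is $(|x|^2-|y|^2)^{-2}$. Conservation of energy therefore gives $\iint_{I\times I}\cosh d\lesssim|I|^2$ for every interval $I\subset[r/2,2r]$. The triangle inequality gives $\cosh d(\phi,\phi')\ge\phi_3/(2\phi_3')$, and so

$$\int_I\phi_3\int_I\phi_3^{-1}\lesssim|I|^2.$$

If the doubled interval $2I$ also lies in $[r/2,2r]$, Cauchy–Schwarz yields

$$|I|^2\le\int_{2I\setminus I}\phi_3\int_{2I}\phi_3^{-1}\lesssim|I|^2\,\frac{\int_{2I\setminus I}\phi_3}{\int_{2I}\phi_3}.$$

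Thus $\int_I\phi_3\le(1-c)\int_{2I}\phi_3$ with $c>0$ independent of $I$ and $t$. Iterating this and using conservation of mass proves (5.2).

Since $\int\mathcal H\Theta=0$, Proposition 2.2 gives

$$\lambda\int\psi=\int L_T\Theta=\int L_t\Theta=\int V(t)\Theta_t.$$

The last integrand is at most $|x|(2\phi_3)^{1/2}|\Theta_t|_t$ in modulus. By (5.1) and (5.2), the region $||x|-r|<\rho$ contributes $O(\rho^{\alpha/2})$. Its complement contributes at most

$$C(T-t)\Big(\int_{||x|-r|\ge\rho}\frac{x^2\phi_3}{(x^2-r^2)^2}\,dx\Big)^{1/2}\le C_\rho(T-t),$$

again by conservation of mass. Let $t\to T$ and then $\rho\to0$. We find that every eigenfunction has integral zero, contradicting Lemma 3.2. ∎

**Proposition 5.2.** *The operator $\mathcal T(T,\lambda)$ is injective for every $\lambda\in\overline{\mathbb C_+}\setminus\{0\}$. It is injective for $\lambda=0$ if $L_T$ is injective.*

*Proof.* Write $L=L_T$, $\mu=\lambda-T$ and $\nu=\lambda+T$. Let $\mathcal TF=0$. Then $F\in\mathbb C^2+H^\infty$, and

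$$\psi_+=G_\mu F,\qquad\psi_-=-G_\nu F$$

are the two frequency projections of $\psi=\psi_++\psi_-\in H^{-m}$. Since $(V_0-\mu)\psi_+=F=-(V_0-\nu)\psi_-$, we have $L\psi=\lambda\psi$, and it suffices to show that $\psi=0$. For $\lambda\in\mathbb C_+$ we have $\psi\in L^2$, and Lemma 5.1 applies. From now on $\lambda$ is real.

*Step 1: the singularities of $\psi$.* By (4.1),

$$\psi_+=\frac{(P_+F)(\mu)}{x-\mu-i0}-\frac{(P_-F)(-\mu)}{x+\mu+i0}\mod H^\infty.$$

The first fraction has negative frequencies and the second has positive frequencies. Neither lies in $L^2$ unless its numerator vanishes. So $\Pi_-\psi_+=0$ forces $(P_+F)(\mu)=0$. Treating $\psi_-$ in the same way, we obtain

$$\psi=\frac{b_-}{x+\mu+i0}+\frac{b_+}{x-\nu-i0}\mod H^\infty, \tag{5.3}$$

where $U_0(-\mu)b_-=-b_-$ and $U_0(\nu)b_+=b_+$. The equation also gives $x\psi\in H^{-m}$.

*Step 2: separating the two poles.* Using $U_0^2=\mathcal H^2=1$, we compute

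$$LP_\pm=P_\pm L\pm\tfrac T2K,\qquad LK+KL=U_0[x,\mathcal H]U_0-[x,\mathcal H]. \tag{5.4}$$

By (2.2), the right side of the second identity vanishes on odd functions. Since $L\psi^o=\lambda\psi^e$, it follows that $(L-\lambda)K\psi^o=-\lambda K\psi$. Hence both

$$\psi^\pm=\lambda P_\pm\psi\pm\tfrac T2K\psi^o$$

solve $(L-\lambda)\psi^\pm=0$. As $K$ is smoothing, (5.3) gives

$$\psi^+=\frac{\lambda b_+}{x-\nu-i0},\qquad\psi^-=\frac{\lambda b_-}{x+\mu+i0}\mod H^\infty.$$

*Step 3: the case $\lambda\ne0$.* Put $b=\lambda b_+$ and

$$\psi_\epsilon=\psi^++\frac b{x-\nu-i\epsilon}-\frac b{x-\nu-i0}\in L^2.$$

The correction has negative frequencies, so $L-\lambda$ acts on it as $V_0-\nu$. Write $(V_0-\nu)b=(x-\nu)\gamma(x)$, where $\gamma$ is smooth and bounded. Then

$$(L-\lambda)\psi_\epsilon=\frac{i\epsilon\,\gamma}{x-\nu-i\epsilon},$$

which is $O(\epsilon^{1/2})$ in $L^2$. In particular $\psi_\epsilon\in\mathcal D$, and

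$$\langle\psi_\epsilon,(L-\lambda)\psi_\epsilon\rangle\longrightarrow i\pi\,b^*J\gamma(\nu)=i\pi\,b^*Jb.$$

Here we used $\gamma(\nu)=b+\nu U_0'(\nu)b$, together with $b^*JU_0'(\nu)b=0$, which holds because $U_0'$ anticommutes with $U_0$.

The left side is real, so $b^*Jb=0$. The form is definite on each eigenline of $U_0(\nu)$, so $b_+=0$. The same computation for $\psi^-$, with $V_0-\mu$ in place of $V_0-\nu$, gives $b_-=0$. Thus $\psi\in L^2$, and $\psi=0$ by Lemma 5.1.

*Step 4: the case $\lambda=0$, with $L$ injective.* Now $L\psi^o=0$, so $K\psi^o$ is an $L^2$ null vector of $L$. Hence $K\psi^o=0$. By (5.4), the odd distributions $P_\pm\psi^o$ then solve $(x\pm T\mathcal H)f=0$. The Fourier transforms of solutions to these equations are multiples of $e^{\pm iT|\xi|}$, which are even. So $\psi^o=0$, and $\psi$ is even.

By (5.3), $\psi$ is smooth except possibly at $x=T>0$. Being even, it is smooth there too. Therefore $\psi\in L^2$, and $\psi=0$. ∎

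## 6. Putting it all together

We prove Proposition 3.1. Take $0<\delta\le1$, or $\delta=0$ if $L_T$ is injective. By Proposition 5.2, Lemma 4.1 applies. It suffices to consider $t_0<t<T$.

For $\mu$ with $\operatorname{Im}\mu=1$, define the matrix-valued function

$$\Omega=S(t)^{-1}\big[(V(t)-\mu)^{-1}\big]\in L^2,$$

with $S(t)^{-1}$ acting on columns. For $f\in\mathcal D$ and $v\in\mathbb C^2$, Proposition 2.2 gives

$$\langle(L_t-\bar\mu)f,\Omega v\rangle=\Big(\int S(t)f\Big)^*Jv=\Big(\int f\Big)^*Jv.$$

So $(L_t-\mu)\Omega=1$ in the sense of distributions. Consequently

$$(L_t-\mu)(\Omega-G_\mu)=-t\,\mathcal HG_\mu.$$

The matrix functions $G_{\mu'}$ are bounded in $H^m\cap W^{m,\infty}$, uniformly for $\operatorname{Im}\mu'=1$. Lemma 4.1 and (4.3) therefore bound $\Omega$ in $H^m$, uniformly in $t$ and $\mu$.

Let $f_\mu=x/(x^2-\mu^2)$. Since $(V-\mu)^{-1}=(V+\mu)/(x^2-\mu^2)$, we have $S(t)\Omega^o=U(t)f_\mu$. Thus $h=U_0\Omega^o$ is uniformly bounded in $H^m$, and $S(t)h=f_\mu$ by Proposition 2.2(b). For $\lambda\in\mathbb C_+$, parts (a) and (c) and parity give

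$$\int(L_t-\lambda)^{-1}h=\int\frac{(V(t)+\lambda)f_\mu}{x^2-\lambda^2}=\int\frac{U(t)f_\mu}{x-\lambda}=2\pi i\,\big(U(t)f_\mu\big)_+(\lambda).$$

By (4.2), the left side is $-2\pi iJ$ times the constant part of $\Gamma(L_t-\lambda)^{-1}h$. Lemma 4.1 bounds its first $m-1$ derivatives uniformly for $|\lambda|\ge\delta$.

Let $\lambda$ tend to the real axis. An odd function $g$ satisfies $g(x)=g_+(x)-g_+(-x)$. We conclude that $U(t)f_\mu$ is bounded in $C^{m-1}(\{|x|\ge\delta\})$, uniformly in $t$ and $\mu$.

Near a point $x_0$ away from the origin, choose $\mu=x_0+i$. Then $|f_\mu(x_0)|=|x_0|/|1-2ix_0|$ is bounded below, and we may divide by $f_\mu$. If $\delta=0$, near the origin we choose $\mu=i$ and divide by $x/(1+x^2)$, which costs one derivative. As $m$ is arbitrary, Proposition 3.1 follows. This completes the proof of Theorem 1.1. ∎

## 7. Global existence and blow-up criteria

We now prove Theorem 1.2, working again with functions on the line.

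*Proof of (1).* We show that

$$N(t)\le\|\zeta_0\|_{\mathbb A}\qquad\text{for all }t. \tag{7.1}$$

By radial Fourier inversion, $\zeta_0$ is a superposition of the functions $j_k(x)=\frac{\sin kx}{kx}$ with total variation $\|\zeta_0\|_{\mathbb A}$. So it suffices to treat multiplication by $j_k$.

Let $g\in\mathcal D$ be odd, and put $\gamma(\xi)=e^{-it\xi}\hat g(\xi)$ for $\xi\ge0$. Then $\gamma(0)=0$, and $\|(x+t\mathcal H)g\|$ is a fixed multiple of $\|\gamma'\|_{L^2(0,\infty)}$. The function corresponding to $j_kg$ is

$$\tilde\gamma(\xi)=\frac1{2k}\int_{|\xi-k|-\xi}^{k}e^{it\omega}\gamma(\xi+\omega)\,d\omega.$$

For $\xi<k$, differentiation produces a boundary term of modulus $|\gamma(k-\xi)|/k\le k^{-1}\int_0^{k-\xi}|\gamma'|$. Hence for all $\xi>0$,

$$|\tilde\gamma'(\xi)|\le\frac1{2k}\int_0^\infty\big(\mathbf 1_{|\xi-\xi'|<k}+\mathbf 1_{\xi+\xi'<k}\big)|\gamma'(\xi')|\,d\xi'.$$

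This kernel is symmetric and has integral $1$ in each variable. Schur's test proves (7.1), and global existence follows from Theorem 1.1.

For sharpness, take (1.5) with $\kappa=a$ at a time $s<0$. This datum blows up, and it equals $2a^2/(x^2+\nu^2)$, where $\nu^2=(a-is)^2+a^2$ and $\operatorname{Re}\nu>0$. Since

$$\frac1{x^2+\nu^2}=\int_0^\infty j_k(x)\,ke^{-\nu k}\,dk,$$

its Wiener norm is $2a^2/(\operatorname{Re}\nu)^2$. This tends to $1$ as $s\to0$. ∎

*Proof of (2).* Let $\mathcal Y$ be the space of odd $\Psi\in L^2$ supported in $[-R,R]$ with $U_0\Psi=\Psi$. It is a Hilbert space under $\langle\cdot,\cdot\rangle$. On it,

$$Q_t(\Psi)=\langle\Psi,(x^2+2t\mathcal A+t^2)\Psi\rangle.$$

Suppose $N(\pm R)\le1$. Then $Q_{\pm R}\ge0$, so the Hermitian form $\langle\cdot,\mathcal A\,\cdot\rangle$ has norm at most $R$ on $\mathcal Y$. By (2.2), $[x^2,\mathcal A]\Psi=\frac i\pi x\,n$, where $n=\int x\Psi$. Multiplication by $x^2-R^2/2$ has norm $R^2/2$ on $\mathcal Y$. Therefore

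$$\frac1\pi|n^*Jn|=|\langle\Psi,[x^2-R^2/2,\mathcal A]\Psi\rangle|\le R^3\langle\Psi,\Psi\rangle. \tag{7.2}$$

Let $\bar U$ be the mean of $U_0$ over $B_R\subset\mathbb R^3$, and let $\omega$ be the left side of (1.4). Then $\bar U^2=\omega$, so $\bar U/\sqrt\omega$ represents a point of $\mathbb H^2$. Choose $v$ with $\bar Uv=\sqrt\omega\,v$ and $v^*Jv=1$. For $\Psi=x\mathbf 1_{|x|<R}P_+v$ we find

$$n=\tfrac{R^3}3(1+\sqrt\omega)\,v,\qquad\langle\Psi,\Psi\rangle=\tfrac{R^3}3(1+\sqrt\omega).$$

Now (7.2) gives $\omega\le(3\pi-1)^2<71$. Thus (1.4) implies $N(R)>1$ or $N(-R)>1$, with a witness in $\mathcal Y$.

If $\zeta_0$ is real on $B_R$, then complex conjugation preserves $\mathcal Y$ and $Q_{-t}(\bar\Psi)=Q_t(\Psi)$. In that case both inequalities hold. Theorem 1.1 concludes the proof. ∎

*Proof of (3).* Let $\mathcal O$ be the set of data with $N(t)>1$ for some $t\in(0,\delta)$. All of them have $T_+<\delta$. For fixed odd $g\in\mathcal D$, the quantity $\|(x+t\mathcal H)(\zeta_0g)\|$ is continuous under convergence of $\zeta_0$ in measure, by dominated convergence. So $\mathcal O$ is open in the $H^s$ topology.

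For density, fix a real datum $\zeta^*$ satisfying (1.4) with $R=1$. One may take $\zeta^*=\tanh(Af)$, with $f\in C_c^\infty$ real, radial and nonconstant on $B_1$, and $A$ large. Let $0\le\chi\le1$ be a smooth radial cut-off, equal to $1$ on $B_1$ and supported in $B_2$. Given $\zeta_0$, put

$$\zeta_0^\epsilon(x)=\big(1-\chi(x/\epsilon)\big)\zeta_0(x)+\chi(x/\epsilon)\,\zeta^*(x/\epsilon).$$

These functions take values in a fixed compact subset of the disc, and $\|\phi_0^\epsilon-\phi_0\|_{H^s(\mathbb R^3)}\lesssim\epsilon^{3/2-s}$. On $B_\epsilon$ they are real and satisfy (1.4). By the proof of (2), they lie in $\mathcal O$ for $\epsilon<\delta$. ∎

## 8. The explicit solutions

We prove Theorem 1.3. In the disc coordinate, (1.1) reads

$$\partial_t\zeta=\tfrac i2\big(\Lambda z-2\zeta\,\Lambda\phi_3+\zeta^2\Lambda\bar z\big). \tag{8.1}$$

Put $w=x^2$. For $\operatorname{Re}\epsilon>0$, partial fractions give

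$$\mathcal H\frac{x}{w+\epsilon^2}=\frac{-i\epsilon}{w+\epsilon^2},\qquad\Lambda\frac1{w+\epsilon^2}=\frac{2\epsilon}{(w+\epsilon^2)^2}. \tag{8.2}$$

### 8.1. Verification of the formula

Set

$$\beta^2=\kappa^2-t^2,\qquad\sigma=w+a^2+\beta^2,\qquad\Phi=\sigma-2iat,$$

so that (1.5) is $\zeta=2a\kappa/\Phi$. With $\epsilon_{1,2}=a\pm\beta$, let

$$Y=|\Phi|^2-4a^2\kappa^2=\sigma^2-4a^2\beta^2=(w+\epsilon_1^2)(w+\epsilon_2^2).$$

The condition $t^2>\kappa^2-a^2$ says that $\operatorname{Re}\epsilon_{1,2}>0$. In that case $Y>0$, $|\zeta|<1$, and

$$z=\frac{4a\kappa\bar\Phi}Y,\qquad\phi_3=1+\frac{8a^2\kappa^2}Y.$$

In particular $\phi(t)\in\mathcal X$. Let $\Sigma=\sigma^2+4a^2\beta^2$. By (8.2), and by continuity when $\beta=0$,

$$\Lambda\frac1Y=\frac{4a^2\sigma-\Sigma}{aY^2},\qquad\Lambda\frac\sigma Y=\frac{2a\Sigma-8a\beta^2\sigma}{Y^2}.$$

After multiplication by $\Phi^2/(2ia\kappa)$, equation (8.1) becomes

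$$2(a-it)=(\Sigma-4iat\sigma)\,\Lambda\frac\sigma Y+(2iat\Sigma-8a^2\beta^2\sigma)\,\Lambda\frac1Y.$$

The right side equals $2(a-it)(\Sigma^2-16a^2\beta^2\sigma^2)/Y^2$, and $\Sigma^2-16a^2\beta^2\sigma^2=Y^2$. So (1.5) is a solution. For $\kappa\ge a$ we have $Y(t,0)=(t^2-\tau^2)^2$, which gives the stated blow-up.

### 8.2. Stability

Let $\kappa>a$, and take $\zeta_0=\zeta(s)$ with $s<-\tau$. Now $\Phi$, $Y$ and $\epsilon_{1,2}$ are evaluated at time $s$. We claim that

$$N(t)>1\qquad\text{whenever }|t+s|<\tau. \tag{8.3}$$

For such $t$, set $\mu=\sqrt{\kappa^2-(t+s)^2}-a>0$ and $\epsilon_3=\mu-it$. Define

$$\psi=\frac{(\Phi,\,2a\kappa)}{Y\,(w+\epsilon_3^2)}=\sum_{j=1}^3\frac{c_j}{w+\epsilon_j^2}.$$

We assume that the $\epsilon_j$ are distinct; the final identity below extends to the other cases by continuity. The function $\Psi=x\psi$ is odd, lies in $\mathcal D$, and satisfies $U_0\Psi=\Psi$.

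The row vector $\psi^*J$ is a scalar multiple of $\varrho=(\bar\Phi,-2a\kappa)$, and $\varrho\psi=(w+\epsilon_3^2)^{-1}$. Hence $\varrho c_j$, an affine function of $w$, vanishes at $w=-\epsilon_j^2$ for $j=1,2$, and equals $1$ there for $j=3$. Its slope is the first component $c_j^1$ of $c_j$. By (8.2),

$$\varrho\,\mathcal H(x\psi)=-\frac{i\epsilon_3}{w+\epsilon_3^2}-i\sum_j\epsilon_jc_j^1.$$

The last sum is the second divided difference of $y\mapsto\sqrt y\,(\Phi(0)-y)$ at the points $\epsilon_j^2$. Thus

$$\sum_j\epsilon_jc_j^1=-\frac{\Phi(0)+\epsilon_1\epsilon_2+\epsilon_3(\epsilon_1+\epsilon_2)}{(\epsilon_1+\epsilon_2)(\epsilon_1+\epsilon_3)(\epsilon_2+\epsilon_3)}=-\frac{a+\epsilon_3-is}{(a+\epsilon_3)^2-\kappa^2+s^2}.$$

Since $t^2+\mu^2-2it\epsilon_3=\epsilon_3^2$, we obtain

$$\varrho\big[(w+t^2+\mu^2)\psi+2t\,\mathcal H(x\psi)\big]=\frac{(a+\mu)^2+(t+s)^2-\kappa^2}{(a+\epsilon_3)^2-\kappa^2+s^2}=0.$$

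Therefore $Q_t(\Psi)=-\mu^2\langle\Psi,\Psi\rangle<0$, which proves (8.3).

The datum $\zeta_0$ has lifespan $T=|s|-\tau$. For any small $\epsilon>0$, Lemma 3.3 gives $\sup_{[0,T-\epsilon]}N<1$, while (8.3) gives $N(T+\epsilon)>1$. By (7.1), $N(t)$ is 1-Lipschitz in $\zeta_0$ for the norm $\mathbb A$, uniformly in $t$. Both inequalities thus persist for nearby data, and Theorem 1.1 gives $|T_+-T|\le\epsilon$. ∎

## 9. Proof of local wellposedness

We check that (1.1) is a symmetrizable quasilinear system, so that the classical theory applies. For $\phi$ in the open future cone, put

$$\mathsf g_\phi(v,v')=v\cdot\eta v'-2\,\frac{(v\cdot\eta\phi)(v'\cdot\eta\phi)}{\phi\cdot\eta\phi}.$$

This form is positive definite, and $\mathsf g_\phi(\eta(\phi\times v),v')=(\phi\times v)\cdot v'$. Calderón's estimate [3], $\|[|D|,f]\|_{L^2\to L^2}\lesssim\|\nabla f\|_\infty$, therefore gives

$$\Big|\int_{\mathbb R^3}\mathsf g_\phi\big(\eta(\phi\times|D|v),v\big)\Big|=\frac12\Big|\int_{\mathbb R^3}v\cdot[\phi\times,|D|]v\Big|\lesssim\|\nabla\phi\|_\infty\|v\|_{L^2}^2.$$

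Combining this with Moser's inequality, we obtain for $k\ge3$

$$\frac d{dt}\sum_{|\alpha|\le k}\int\mathsf g_\phi\big(\partial^\alpha(\phi-p),\partial^\alpha(\phi-p)\big)\le C_k\|\phi-p\|_{H^k}^2.$$

For maps into $\mathbb H^2$, the constant depends only on $\|\phi\|_\infty+\|\nabla\phi\|_\infty+\||D|\phi\|_\infty$. The corresponding $L^2$ estimate holds for the difference of two solutions.

These are the two estimates used in the mollifier construction for symmetrizable systems [17, Chapter 16]. It yields existence, uniqueness, persistence of regularity, and continuation as long as the displayed quantity stays bounded. That quantity is controlled by $\|\phi\|_{C^2}$.

The constraint is preserved because $\phi\cdot\eta\,\partial_t\phi=0$, and radial symmetry is preserved by uniqueness. Finally,

$$\dot M=-\operatorname{Im}\int\bar z\,|D|z=0,$$

and $E=\pi^2\int(\phi-p)\cdot\eta|D|\phi$ has derivative $2\pi^2\int(\phi\times|D|\phi)\cdot|D|\phi=0$. ∎

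## References

[1] S. Agmon, *Spectral properties of Schrödinger operators and scattering theory*, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 2 (1975), 151–218.

[2] B. Berntson, R. Klabbers and E. Langmann, *Multi-solitons of the half-wave maps equation and Calogero–Moser spin-pole dynamics*, J. Phys. A 53 (2020), 505702.

[3] A. P. Calderón, *Commutators of singular integral operators*, Proc. Nat. Acad. Sci. USA 53 (1965), 1092–1099.

[4] P. Gérard, *An explicit formula for the Benjamin–Ono equation*, Tunisian J. Math. 5 (2023), 593–603.

[5] P. Gérard and E. Lenzmann, *A Lax pair structure for the half-wave maps equation*, Lett. Math. Phys. 108 (2018), 1635–1648.

[6] P. Gérard and E. Lenzmann, *Global well-posedness and soliton resolution for the half-wave maps equation with rational data*, Forum Math. Sigma (2025).

[7] P. Gérard and E. Lenzmann, *The half-wave maps equation on $\mathbb T$: global well-posedness in $H^{1/2}$ and almost periodicity*, arXiv:2602.20895.

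[8] R. T. Glassey, *On the blowing up of solutions to the Cauchy problem for nonlinear Schrödinger equations*, J. Math. Phys. 18 (1977), 1794–1797.

[9] A. Kiesenhofer and J. Krieger, *Small data global regularity for half-wave maps in $n=4$ dimensions*, Comm. Partial Differential Equations 46 (2021), 2305–2324.

[10] J. Krieger and Y. Sire, *Small data global regularity for half-wave maps*, Anal. PDE 11 (2018), 661–682.

[11] E. Lenzmann and J. Sok, *Derivation of the half-wave maps equation from Calogero–Moser spin systems*, arXiv:2007.15323.

[12] Y. Liu, *Global well-posedness for half-wave maps with $S^2$ and $\mathbb H^2$ targets for small smooth initial data*, arXiv:2109.13657.

[13] K. Marsden, *Global solutions to the 3D half-wave maps equation with angular regularity*, arXiv:2403.14567.

[14] F. Merle, P. Raphaël, I. Rodnianski and J. Szeftel, *On blow up for the energy super critical defocusing nonlinear Schrödinger equations*, Invent. Math. 227 (2022), 247–413.

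[15] S. Reyes Farina, *On uniqueness for hyperbolic half-wave maps in dimension $d\ge3$*, arXiv:2407.06448.

[16] F. Tang and S.-F. Tian, *Sharp well-posedness and soliton resolution for the half-wave maps equation in $H^{1/2}_\bullet$*, arXiv:2610.36676.

[17] M. E. Taylor, *Partial Differential Equations III: Nonlinear Equations*, 2nd ed., Springer, 2011.

[18] T. Zhou and M. Stone, *Solitons in a continuous classical Haldane–Shastry spin chain*, Phys. Lett. A 379 (2015), 2817–2825.
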